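# Lower-tail large deviations of the KPZ equation for general initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the long-time lower-tail large deviation principle, at speed $T^2$, for the KPZ equation with general initial data, jointly at finitely many space-time points. The rate function is the infimum of a local convex action, whose Lagrangian we identify in terms of the ground state energy of the quantum Toda chain. For flat and Brownian data we obtain closed forms. Along the way we compute all real Lyapunov exponents of the stochastic heat equation on a circle of any length.

## 1. Introduction

Let $Z$ solve the stochastic heat equation $\partial_tZ=\frac12\partial_x^2Z+\xi Z$, where $\xi$ is space-time white noise. Then $H=\log Z$ is the Hopf–Cole solution of the KPZ equation.

### Previous results

Ghosal and Lin [GL] found the upper-tail rate function of $H(T,0)$, at speed $T$, for general initial data. They left the lower tail open. The lower tail has speed $T^2$, because a whole two-dimensional region of the noise must be atypical.

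For the narrow wedge $Z(0,\cdot)=\delta_0$, Tsai [T] proved the prediction of [SMP] (see also [CC]): for $\tau,s>0$,
$$\lim_{T\to\infty}T^{-2}\log\mathbb P\Big(H(\tau T,0)+\frac{\tau T}{24}\le -sT\Big)=-\frac{\tau^2}{4}\Phi\Big(\frac{2s}{\tau}\Big),\tag{1}$$
where
$$\Phi(\zeta)=\frac{4}{15\pi^6}\big((1+\pi^2\zeta)^{5/2}-1\big)-\frac{2\zeta}{3\pi^4}-\frac{\zeta^2}{2\pi^2}.$$
These proofs use a determinantal formula that is not available for general data. For general data, Corwin and Ghosal [CG] proved upper bounds on the lower tail. To our knowledge, even the existence of a long-time rate function was open for flat data.

Several related problems have been solved.

- Lin and Tsai [LT] treated short times.
- Quastel and Rodriguez [QR] found the leading cubic lower tail of the KPZ fixed point for parabolic and asymptotically quadratic data.
- Olla and Tsai [OT] proved process-level bounds at speed $N^2$ for TASEP.
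- In first-passage percolation, non-explicit rate functions at this speed were constructed in [BGS, V].

### Results

For $P>0$, consider the quantum Toda chain at pressure $P$:
$$\mathcal H_n(P)=\sum_{k=1}^n\Big(-\tfrac12\partial_{x_k}^2+e^{-(x_k-x_{k-1})}+P(x_k-x_{k-1})\Big)\quad\text{on }L^2(\mathbb R^n),\qquad x_0=0.$$
Define
$$G(P)=\lim_{n\to\infty}\frac{\inf\operatorname{spec}\mathcal H_n(P)}{n},\qquad W(\rho)=2\int_0^\rho G(P)\,dP-\rho G(\rho),\qquad L(y)=\sup_{\rho\ge0}\{\rho y-W(\rho)\},$$
with $W(0)=0$. We will show that these functions are well defined and finite, and that $W\ge0$. Thus $L$ is convex, nondecreasing, and zero on $(-\infty,0]$.

Fix $t_*>0$. For a locally Lipschitz function $h$ on $[0,t_*]\times\mathbb R$, put
$$w_h=\tfrac12(\partial_xh)^2-\partial_th,\qquad \mathcal A(h)=\int_0^{t_*}\!\!\int_{\mathbb R}L(w_h)\,dx\,dt .$$

Let $f:\mathbb R\to[-\infty,\infty)$ be upper semicontinuous and not identically $-\infty$. Deterministic positive measures $(\mu_T)_{T\ge1}$ on $\mathbb R$ have *profile* $f$ if the following hold.

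- **(A1)** For open intervals $U$, $\liminf T^{-1}\log\mu_T(TU)\ge\sup_Uf$. For compact intervals $U$, $\limsup T^{-1}\log\mu_T(TU)\le\sup_Uf$.
- **(A2)** For some $A<\infty$ and $\alpha\in(0,1/t_*)$, we have $\mu_T([-r,r])\le\exp(AT+\alpha r^2/2T)$ for all $r\ge0$ and $T\ge 1$.

This includes flat, half-flat, parabolic and multiple narrow wedge data. Let $H$ start from $Z(0,\cdot)=\mu_T$, and set
$$h_T(t,x)=T^{-1}H(Tt,Tx)+t/24 .$$

**Theorem 1.** *Suppose $(\mu_T)$ has profile $f$. For any points $q_i=(t_i,x_i)\in(0,t_*]\times\mathbb R$, $1\le i\le \ell$, and any $z\in\mathbb R^\ell$,*
$$\lim_{T\to\infty}T^{-2}\log\mathbb P\big(h_T(q_i)\le z_i\text{ for all }i\big)=-I(z),$$
*where*
$$I(z)=\inf\{\mathcal A(h):\ h(0,\cdot)\ge f,\ h(q_i)\le z_i\text{ for all }i\}.$$
*The function $I$ is finite and convex.*

**Theorem 2.** *Let $s>0$ and $H(0,\cdot)=H_0$.*

*(a) If $H_0$ is deterministic, measurable, locally bounded and $o(|x|)$, in particular if $H_0=0$, then*
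$$\lim_{T\to\infty}T^{-2}\log\mathbb P\big(H(T,0)+T/24\le-sT\big)=-\tfrac12\Phi(2s).$$

*(b) Let $H_0$ be a two-sided Brownian motion independent of $\xi$, with $H_0(0)=0$ and with arbitrary drifts and positive diffusion coefficients on the two sides. Then the limit is $-\frac14\Phi(2s)$.*

The function $L$ is identified through an exact result on the circle $\mathbb T_\beta=\mathbb R/\beta\mathbb Z$. Write $\langle f,g\rangle=\int_{\mathbb T_\beta}fg$ and $\bar f=\langle f,1\rangle/\beta$. Let $b$ be a Brownian bridge of length $\beta$ minus its average. For $N\in\mathbb R$, let $\kappa(N,\beta)$ be the spectral radius, on $L^2(\text{law of }b)$, of
$$\mathcal KF(a)=\mathbb E_b[k(a,b)F(b)],\qquad k(a,b)=\langle e^a,e^{-b}\rangle^{-N}.$$

**Theorem 3.** *Let $Z_t$ solve the stochastic heat equation on $\mathbb T_\beta$ with continuous positive initial data. For every real $N$,*
$$\lambda(N,\beta):=\lim_{t\to\infty}\frac1t\log\mathbb E\langle Z_t,1\rangle^{-N}=\frac N{24}+\frac N{2\beta}-\int_0^N\partial_\beta\log\kappa(r,\beta)\,dr .$$

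The first two cumulants of the height on the circle were known rigorously [GK, DGK]. Brunet and Derrida [BD] and Barraquand and Le Doussal [BLD] derived functional equations for $\lambda$ by non-rigorous methods. Our formula has a different form, and we do not prove its equivalence with theirs.

**Method.** The height is a convex increasing function of the noise, so joint lower-tail probabilities are log-concave in their thresholds. This lets us mollify the random height profile without decreasing the probability of the constraints it imposes. The problem then splits into cells, whose cost we compute on a circle, where the evolution commutes with $\mathcal K$.

Links between KPZ and the Toda chain go back to O'Connell [O]; see also [DS]. The reflection used for Theorem 2(a) is a long-time analogue of a weak-noise argument of Smith and Meerson [SM]. The agreement of the Brownian and narrow wedge tails was anticipated in [KLD].

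## 2. Tools

### 2.1 The Green's function

Let $Z(s,x;t,y)$ be the Green's function and $p_t$ the heat kernel. A hat denotes multiplication by $e^{(\text{elapsed time})/24}$.

We use the standard properties of $Z$ (see [AJRS]): continuity, positivity, the Chapman–Kolmogorov identity, independence over disjoint time intervals, and invariance under translations, time reversal and shears. In particular,
$$Z(0,x;t,y)\overset d=e^{-(x-y)^2/2t}Z(0,0;t,0).$$
All these properties except shear invariance also hold on a circle.

The shape theorem of [JRS] implies that for all $R,\eta>0$, with probability tending to one,
$$\hat Z(s,x;t,y)\le e^{\eta T}p_{t-s}(y-x)\quad\text{for all }0\le s<t\le t_*T,\ |x|,|y|\le RT.\tag{2}$$

### 2.2 Restricted partition functions

Let $\nu$ be a finite measure on paths, obtained by restricting a mixture of Brownian bridges to a Borel set. Let $\mathcal F_n$ be generated by the standard Gaussians $\xi_\square=\xi(\square)/\sqrt{|\square|}$, where $\square$ ranges over the dyadic rectangles of generation $n$ within distance $n$ of the origin. Let $a_\square(\omega)$ be the time spent by the path $\omega$ in $\square$, divided by $\sqrt{|\square|}$. Then
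$$Z_n[\nu]=\int\exp\Big(\sum_\square\big(a_\square(\omega)\xi_\square-\tfrac12a_\square(\omega)^2\big)\Big)\nu(d\omega)$$
is a martingale.

For a single bridge of mass $p_{t-s}(y-x)$, comparison of chaos expansions gives $Z_n[\nu]=\mathbb E[Z(s,x;t,y)\mid\mathcal F_n]$. By domination and Minkowski's inequality, $Z_n[\nu]$ is bounded in $L^2$ for every $\nu$ as above. We call its limit $Z[\nu]$ the *contribution* of these paths.

The contribution is additive in $\nu$, and its chaos kernels are the finite-dimensional densities of $\nu$. Consequently it is covariant under translations and shears. If the paths stay in a given region, it depends only on the noise there, in the same way on the line and on a circle. If the noise is shifted by a bounded $\varphi\in L^2$, its mean becomes $\int\exp(\int\varphi(s,\omega_s)ds)\,\nu(d\omega)$.

By the Cameron–Martin formula and Cauchy–Schwarz:

**(CM)** An event that has probability at least $\frac12$ after a shift of Cameron–Martin norm $\sigma$ has original probability at least $\frac14e^{-\sigma^2}$.

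Let $\mathcal C$ be the class of limits in probability of convex, coordinatewise nondecreasing functions of finitely many $\xi_\square$ of a common generation. It contains every $\log Z[\nu]$. By Riemann approximation it also contains averages of $\log Z(s,x;t,y)$ over intervals of endpoints.

**(FKG)** Events of the form $\{X_j\le a_j\text{ for all }j\}$, with countably many $X_j\in\mathcal C$, are positively correlated.

**(LC)** For $X_1,\dots,X_J\in\mathcal C$, the function $a\mapsto\mathbb P(X_j\le a_j\text{ for all }j)$ is log-concave on $\mathbb R^J$.

For the finite-dimensional approximations, these are Harris's inequality and Prékopa's theorem. To pass to the limit, raise all thresholds by $\varepsilon$, take the limit, and let $\varepsilon\downarrow0$.

### 2.3 Connecting estimates

**Lemma 4.** *For a probability measure $\pi$ on pairs of points, put*
$$X_\pi=\int\log\hat Z(0,x;\tau T,y)\,\pi(dx,dy).$$

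*(a) Fix $r,\eta>0$. For each sufficiently small $\tau>0$ and all large $T$, the following holds on the line and on every circle of length at least $T$. For all $\pi$ supported in $\{|x-y|\le4\tau T\}$,*
$$\mathbb Ee^{-rTX_\pi}\le2e^{r\eta T^2},\qquad\text{and hence}\qquad\mathbb P(X_\pi\le-2\eta T)\le2e^{-r\eta T^2}.$$

*(b) Fix $C,R>0$ and $0<\tau_1<\tau_2$. There is $M$ such that on the line, for each $\tau\in[\tau_1,\tau_2]$, all large $T$, and all $\pi$ supported in $\{|x-y|\le RT\}$,*
$$\mathbb P(X_\pi\le-MT)\le2e^{-CT^2}.$$

*Proof.* Suppose $X$ has a log-concave distribution function, with $\mathbb P(X\le a)\ge\frac12$ and $\mathbb P(X\le-a)\le\frac12e^{-4Na}$ for some $a,N>0$. Concavity gives $\mathbb P(X\le-a-v)\le e^{-2Nv}$ for $v\ge0$. Therefore
$$\mathbb Ee^{-NX}\le2e^{Na}.\tag{3}$$
By Jensen's inequality, (3) passes to averages of such variables. So it suffices to check these hypotheses for a single pair $(x,y)$.

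(a) On the line write $\hat Z=\hat Z^\circ+\hat Z^\times$, where $\hat Z^\circ$ is the contribution of paths that stay at distance less than $T/2$ from $x$. The Green's function on the circle also dominates a copy of $\hat Z^\circ$.

For small $\tau$ and large $T$,
$$\mathbb E\hat Z^\times\le2e^{\tau T/24-T/(8\tau)}\le\tfrac12e^{-\eta T}.$$
So (FKG) and shear invariance give
$$\mathbb P(\hat Z^\circ\le e^{-\eta T})\le2\,\mathbb P(\hat Z\le2e^{-\eta T})\le2\,\mathbb P\big(\hat Z(0,0;\tau T,0)\le e^{-\eta T/2}\big).$$
Since $\tau^2\Phi(\eta/\tau)\to\infty$ as $\tau\to0$, (1) bounds this by $\frac12e^{-4r\eta T^2}$. Markov's inequality gives $\mathbb P(\hat Z^\circ\le e^{\eta T})\ge\frac12$. Apply (3) to $\log\hat Z^\circ$ with $a=\eta T$ and $N=rT$.

(b) Apply (3) to $\log\hat Z$ with $a=MT/2$ and $N=2CT/M$. For large $M$, its hypotheses follow from (1), shear invariance and Markov's inequality. ∎

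## 3. The equation on a circle

### 3.1 The stationary solution

For a mean-zero function $a$ on $\mathbb T_\beta$, let $c_j(a)$, $j\geq1$, be the coefficients of $a'$ in the real trigonometric orthonormal basis, ordered by frequency. The $c_j(b)$ are independent standard Gaussians.

Start the KPZ equation from $H_0=b$. Write $H_t=u_t+D_t$ with $D_t=\bar H_t$, and put $\Xi_t=\xi([0,t]\times\mathbb T_\beta)$. We use three known facts.

**(P1)** The process $u$ is stationary and independent of $\Xi$, and $(u_0,u_t,D_t)\overset d=(-u_t,-u_0,D_t)$.

**(P2)** With convergence in $L^2$,
$$D_t=-\Big(\frac1{24}+\frac1{2\beta}\Big)t+\frac{\Xi_t}\beta+\frac1{2\beta}\lim_{J\to\infty}\int_0^t\sum_{j\le J}\big(c_j(u_s)^2-1\big)\,ds .$$

**(P3)** The solution with $Z_0=1$ has finite moments of all real orders (see [GK]). By comparison and Jensen's inequality, $D_t$ therefore has all exponential moments.

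Facts (P1) and (P2) describe the stationary Hopf–Cole solution as an energy solution [GP]. To fix the constant on the circle, we recall how they follow from the Funaki–Quastel approximation.

Let $\chi_\varepsilon$ be the Fourier multiplier $\chi(\varepsilon k)$, where $\chi\in C_c^\infty$ is even and $\chi(0)=1$. Let $\beta C_\varepsilon=\sum_k\chi(\varepsilon k)^2$, including $k=0$. The solutions of
$$\partial_th=\tfrac12\partial_x^2h+\tfrac12\chi_\varepsilon^2\big((\partial_xh)^2-C_\varepsilon\big)+\chi_\varepsilon\xi,\qquad h_0=\chi_\varepsilon b,$$
converge to $H+t/24$. See [FQ] and [Ho, Theorem 1.1]. A general coupling constant, which by scaling is a general $\beta$, is covered by [FH].

The nonzero modes of $\partial_xh$, normalized by their multipliers $\chi_j$, form a finite-dimensional diffusion $(c_j^\varepsilon)$. Its generator is an Ornstein–Uhlenbeck generator plus a quadratic drift that preserves the standard Gaussian measure. Reversing time therefore has the same effect as changing sign. Moreover,
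$$\beta\bar h_t=\Xi_t-\frac t2+\frac12\int_0^t\sum_j\chi_j^2\big((c_j^\varepsilon)^2-1\big)\,ds .$$
The forward-backward martingale decomposition bounds the second moment of the part with $j>J$ by $O(t\sum_{j>J}j^{-2})$, uniformly in $\varepsilon$. Letting $\varepsilon\to0$ gives (P1) and (P2).

### 3.2 Proof of Theorem 3

**Step 1: the principal eigenfunction.** We have
$$0<k(a,b)\le\beta^{-N}e^{|N|(\|a\|_\infty+\|b\|_\infty)},$$
so $\mathcal K$ is Hilbert–Schmidt. By Jentzsch's theorem, $\kappa$ is a positive, algebraically simple, strictly dominant eigenvalue, with a positive eigenfunction $\psi$. Since $k(a,b)=k(-b,-a)$, the left eigenfunction is $\check\psi(b)=\psi(-b)$. Normalize so that $\mathbb E_b[\psi\check\psi]=1$.

For continuous $f>0$ define
$$\Psi(f)=\kappa^{-1}\mathbb E_b\big[\langle f,e^{-b}\rangle^{-N}\psi(b)\big].$$
We take the version $\psi(a)=\Psi(e^a)$. The functional $\Psi$ is monotone and homogeneous of degree $-N$. For constants $0<c\le C<\infty$ depending on $N$ and $\beta$,
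$$c\langle f,1\rangle^{-N}\le\Psi(f)\le C\langle f,1\rangle^{-N}.\tag{4}$$
In particular $\psi$ has all moments. It is differentiable, with $|d\psi(a)[v]|\le|N|\psi(a)\|v\|_\infty$.

**Step 2: commutation.** Write $Z_t^f$ for the solution started from $f$. Time reversal of the Green's function gives $\langle Z_t^f,g\rangle\overset d=\langle f,Z_t^g\rangle$.

Define $S_tF(a)=\mathbb E[e^{-N\bar H_t}F(H_t-\bar H_t)\mid H_0=a]$. For $F\ge0$, Tonelli's theorem gives
$$\begin{aligned}
S_t\mathcal KF(a)&=\mathbb E\big[\langle Z_t^{e^a},e^{-b}\rangle^{-N}F(b)\big]
=\mathbb E\big[\langle e^a,Z_t^{e^{-b}}\rangle^{-N}F(b)\big]\\
&=\mathbb E\big[e^{-ND_t}\langle e^a,e^{u_t}\rangle^{-N}F(-u_0)\big]\\
&=\mathbb E\big[e^{-ND_t}\langle e^a,e^{-u_0}\rangle^{-N}F(u_t)\big]=\mathcal KS_tF(a).
\end{aligned}$$
The third equality uses $-b\overset d=b$, and the fourth uses (P1).

By (4) and (P3), $S_t\psi(a)\le C_te^{|N|\|a\|_\infty}$, so $S_t\psi\in L^2$. Simplicity of $\kappa$ now gives $S_t\psi=c(t)\psi$ almost everywhere. Both sides are continuous in $a$, by comparison of solutions, so the identity holds everywhere. The semigroup property gives $c(t)=e^{\lambda t}$ for some $\lambda$. Thus
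$$\mathbb E\Psi(Z_t^f)=e^{\lambda t}\Psi(f).\tag{5}$$
By (4), this $\lambda$ is the limit in the theorem. By (P1) and (5), for $F\ge0$,
$$\mathbb E\big[\check\psi(u_0)e^{-ND_t}F(u_t)\big]=e^{\lambda t}\,\mathbb E_b[\check\psi F].\tag{6}$$

**Step 3: the derivative in $N$.** Define a probability measure by
$$d\tilde{\mathbb P}=\check\psi(u_0)e^{-ND_1-\lambda}\psi(u_1)\,d\mathbb P .$$
Equations (5) and (6) give
$$\mathbb E\big[\check\psi_N(u_0)(e^{-N'D_1}-e^{-ND_1})\psi_{N'}(u_1)\big]=(e^{\lambda(N')}-e^{\lambda(N)})\,\mathbb E_b[\check\psi_N\psi_{N'}].$$
By perturbation theory for a simple eigenvalue, $\psi_{N'}\to\psi_N$ in $L^2$ as $N'\to N$. Dividing by $N'-N$ and using (P3), we obtain $\partial_N\lambda=-\tilde{\mathbb E}D_1$.

By (5), (6) and the Markov property, under $\tilde{\mathbb P}$ each $u_s$, $s\in[0,1]$, has density $\psi\check\psi$ with respect to the law of $b$. By (P2), $d\tilde{\mathbb P}/d\mathbb P$ is a function of $u$ times $e^{-N\Xi_1/\beta}$. Since $\Xi_1$ has variance $\beta$ and is independent of $u$, we get $\tilde{\mathbb E}\,\Xi_1=-N$. Hence (P2) yields
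$$\partial_N\lambda=\frac1{24}+\frac1{2\beta}+\frac N\beta-\frac1{2\beta}\sum_j\mathbb E_b\big[(c_j^2-1)\psi\check\psi\big].\tag{7}$$

Let $\mathcal DF(b)=\frac d{d\sigma}F(\sigma b)|_{\sigma=1}$. Gaussian integration by parts gives $\mathbb E_b[(c_j^2-1)F]=\mathbb E_b[c_j\partial_{c_j}F]$. The Fourier series of $b$ converges in the supremum norm in every $L^p$. With the derivative bound from Step 1, it follows that the sum in (7) equals $\mathbb E_b[\mathcal D(\psi\check\psi)]$.

**Step 4: the derivative in $\beta$.** Realize all the operators $\mathcal K$ on one space by writing $b(x)=\sqrt\beta\,b_1(x/\beta)$, with $b_1$ on the unit circle. The kernel becomes
$$k=\beta^{-N}\Big(\int_0^1e^{\sqrt\beta(a_1-b_1)}\Big)^{-N}.$$
It is smooth in $(N,\beta)$ in Hilbert–Schmidt norm, and
$$\partial_\beta k=-\frac N\beta k+\frac1{2\beta}(\mathcal D_a+\mathcal D_b)k .$$
First-order perturbation theory gives $\partial_\beta\kappa=\mathbb E_{a,b}[\check\psi(a)\,\partial_\beta k(a,b)\,\psi(b)]$, with $a$ an independent copy of $b$. Differentiating the two eigenvalue equations gives
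$$\mathbb E_b[\mathcal D_ak\,\psi(b)]=\kappa\,\mathcal D\psi(a),\qquad \mathbb E_a[\check\psi(a)\,\mathcal D_bk]=\kappa\,\mathcal D\check\psi(b).$$
Therefore
$$\partial_\beta\log\kappa=-\frac N\beta+\frac1{2\beta}\mathbb E_b[\mathcal D(\psi\check\psi)].$$
Comparing with (7), we find $\partial_N\lambda=\frac1{24}+\frac1{2\beta}-\partial_\beta\log\kappa$. Since $\lambda(0,\beta)=0$, the theorem follows. ∎

### 3.3 Large circles

Put $\hat\lambda=\lambda-N/24$. This function is convex in $N$ and vanishes at $0$. Its derivative there is $1/(2\beta)$, because $\kappa(0,\beta)=1$. Thus $\hat\lambda\ge0$ for $N\ge0$.

**Proposition 5.** *The functions $G$ and $W$ are well defined, and for $\rho>0$,*
$$\lim_{\beta\to\infty}\hat\lambda(\rho\beta,\beta)/\beta=W(\rho).\tag{8}$$
*Moreover, if $Z_0=1$, then for all $N,t>0$,*
$$\mathbb E\big(\overline{\hat Z_t}\big)^{-N}\le e^{\hat\lambda(N,\beta)t}\le\mathbb E\exp\big(-N\,\overline{\log\hat Z_t}\big).\tag{9}$$

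*Proof.* Apply the Feynman–Kac formula to $\operatorname{Tr}e^{-\beta\mathcal H_n(N/\beta)}$. Write each Brownian loop as its average plus a copy $b_k$ of $b$. Integrate out the averages using $\int_{\mathbb R}\exp(-ve^{-r}-Nr)\,dr=\Gamma(N)v^{-N}$. With $b_0=0$, this gives
$$\operatorname{Tr}e^{-\beta\mathcal H_n(N/\beta)}=\Big(\frac{\Gamma(N)}{\sqrt{2\pi\beta}}\Big)^n\,\mathbb E\prod_{k=1}^nk(b_{k-1},b_k).$$
Consequently
$$\mathcal F(N,\beta):=\lim_{n}\frac1n\log\operatorname{Tr}e^{-\beta\mathcal H_n(N/\beta)}=\log\frac{\Gamma(N)\kappa(N,\beta)}{\sqrt{2\pi\beta}},$$
and Theorem 3 becomes
$$\hat\lambda(N,\beta)=-\partial_\beta\int_0^N\mathcal F(r,\beta)\,dr.\tag{10}$$
The operator $\beta\mathcal H_n(N/\beta)$ is affine in $\beta$. By the Gibbs variational principle, $\mathcal F(N,\cdot)$ is convex.

Let $G_\beta(P)=-\mathcal F(\beta P,\beta)/\beta$. This increases with $\beta$, since $(\operatorname{Tr}e^{-\beta\mathcal H_n})^{1/\beta}$ decreases. For $E_n=\inf\operatorname{spec}\mathcal H_n(P)$ and $\beta>1$,
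$$e^{-\beta E_n}\le\operatorname{Tr}e^{-\beta\mathcal H_n}\le e^{-(\beta-1)E_n}\operatorname{Tr}e^{-\mathcal H_n}.$$
Hence
$$G_\beta\le\liminf\frac{E_n}n\le\limsup\frac{E_n}n\le\frac{\beta G_\beta-G_1}{\beta-1}.$$
So $G$ exists, is finite, and $G_\beta\uparrow G$. It is concave, hence continuous and bounded above near $0$. It is integrable near $0$ because $G\ge G_1=\log P+O(1)$.

By monotone convergence, as $\sigma\to\infty$,
$$\sigma^{-2}\int_0^{\sigma\rho}\mathcal F(r,\sigma\beta)\,dr\longrightarrow-\beta^2\int_0^{\rho/\beta}G(P)\,dP .$$
These functions of $\beta$ are convex and the limit is differentiable, so their derivatives converge. At $\beta=1$, this and (10) give (8).

For (9), let $N>0$. The functional $\Psi(f)$ is convex in $f$, by its definition. Since $\kappa^{-n}\mathcal K^n1$ converges in $L^2$ to a positive multiple of $\psi$, the function $\Psi(e^h)$ is a constant times the pointwise limit of
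$$\kappa^{-n}\,\mathbb E\big[k(h,b_1)k(b_1,b_2)\cdots k(b_{n-1},b_n)\big].$$
The integrand is jointly log-concave in $(h,b_1,\dots,b_n)$. Prékopa's theorem, applied to Fourier truncations, shows that $h\mapsto\Psi(e^h)$ is log-concave. The same representation shows that $\Psi$ is rotation invariant.

Averaging $f$, and then $\log f$, over rotations therefore gives
$$\bar f^{\,-N}\le\Psi(f)/\Psi(1)\le\exp(-N\,\overline{\log f}).$$
Take $f=\hat Z_t$ and use (5). ∎

## 4. The cost of one cell

For $m>0$ and $K\ge1$, define on the line
$$Y=\int_0^{Km}\!\!\int_0^{Km}\hat Z(0,x;m,y)\,dx\,dy .$$
Let $Y^\circ\le Y$ be the contribution of the paths that stay in $(0,Km)$.

**Proposition 6.** *The function $L$ is finite. For each $B>0$ there is $C_B$ such that for all $K\ge1$ and $|y|\le B$,*
$$\limsup_{m\to\infty}m^{-2}\log\mathbb P(Y^\circ\le e^{-ym})\le-KL(y)+C_B,$$
$$\liminf_{m\to\infty}m^{-2}\log\mathbb P(Y\le e^{-ym})\ge-KL(y)-C_B .$$

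*Proof.* On the circle of length $\beta=Km$, with $Z_0=1$, put $Y^c=\langle\hat Z_m,1\rangle$ and
$$F_m(y)=-(Km^2)^{-1}\log\mathbb P(Y^c\le e^{-ym}).$$
We first prove that $F_m\to L$ for each fixed $K$.

**Step 1: limit points are at least $L$.** Each $F_m$ is nonnegative and nondecreasing, and is convex by (LC). Shifting the noise by $-(|y|+1)$ and applying (CM) gives $F_m(y)\le(|y|+1)^2+o(1)$. So every sequence of values of $m$ tending to infinity has a subsequence along which $F_m$ converges locally uniformly to a finite convex function $F$. Markov's inequality gives $F(-\frac12)=0$.

For $m\ge1$, the first inequality in (9) gives
$$\mathbb P(Y^c\le v)\le v^Ne^{\hat\lambda(N,\beta)m}\qquad(v,N>0).\tag{11}$$
Taking $N=\rho\beta$ and using (8), we obtain $F\ge L$. In particular $L$ is finite.

**Step 2: limit points are at most $L$.** Fix $\rho,\eta>0$ and put $N=\rho\beta$. Divide the circle into $J$ equal arcs $U_j$, of length $\tau m$ with $\tau=K/J$. Let
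$$X_j=\log\int_{U_j}\hat Z_m,\qquad \bar X=J^{-1}\sum_jX_j.$$

For an endpoint in $U_j$, restrict the Chapman–Kolmogorov integral at time $m$ to $U_j$ and apply Jensen's inequality. Averaging over the endpoint gives
$$\overline{\log\hat Z_{m+\tau m}}\ge\bar X+\int\log\hat Z(m,x;m+\tau m,x')\,\pi(dx,dx').$$
Here $\pi$ is a probability measure on $\{|x-x'|\le\tau m\}$ that depends only on the noise before time $m$. For a sufficiently large fixed $J$, Lemma 4(a), (9) and $\hat\lambda\ge0$ imply
$$e^{\hat\lambda m}\le2e^{\rho\eta Km^2}\,\mathbb Ee^{-N\bar X}.\tag{12}$$

We claim that for large $m$ and all $y\ge-\frac12$,
$$\mathbb P(\bar X\le-ym)\le2\big(Jm(1+y)+1\big)^J\,\mathbb P(Y^c\le Je^{2-ym}).\tag{13}$$
Let $S=\lfloor J(m+ym-1)\rfloor$. If $\bar X\le-ym$, the integers $\lfloor(m-X_j)_+\rfloor$ have sum at least $S$. Hence there are integers $k_j\ge0$ with sum $S$ such that $X_j\le m-k_j$ whenever $k_j>0$.

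There are at most $(S+1)^J$ such vectors $(k_j)$. Fix one. The event $\{X_j\le m\text{ for all }j\}$ has probability at least $\frac12$. By (FKG), the event associated with $(k_j)$ therefore has probability at most $2\,\mathbb P(X_j\le m-k_j\text{ for all }j)$.

The law of $(X_j)$ is cyclically invariant. Averaging the thresholds over cyclic shifts and using (LC) gives
$$\mathbb P(X_j\le m-k_j\text{ for all }j)\le\mathbb P(X_j\le m-S/J\text{ for all }j).$$
Since $m-S/J\le2-ym$, this proves (13).

Now
$$\mathbb Ee^{-N\bar X}\le e^{-Nm/2}+Nm\int_{-1/2}^\infty e^{Nmy}\,\mathbb P(\bar X\le-ym)\,dy .$$
Insert (13). Use $F_m\to F$ on compact sets, and use (11) with exponent $2N$ for large $y$. Since $F(-\frac12)=0$, we get
$$\limsup(Km^2)^{-1}\log\mathbb Ee^{-N\bar X}\le\sup_y\{\rho y-F(y)\}.$$
By (12) and (8), letting $\eta\to0$,
$$W(\rho)\le\sup_y\{\rho y-F(y)\}.$$
This also holds for $\rho=0$. Given $y_0$, choose a subgradient $\rho\ge0$ of $F$ at $y_0$. Then $F(y_0)\le\rho y_0-W(\rho)\le L(y_0)$. Thus $F_m\to L$ locally uniformly.

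**Step 3: cutting the circle.** Couple the noises on the line and the circle so that they agree on $(0,Km)$. Each of $Y$ and $Y^c$ equals $Y^\circ$ plus a contribution $Y^\times$ from paths that touch $\{0,Km\}$.

Put $a=B+1$ and $V=\sqrt{8a}$. Shift the noise by $-a$ within distance $Vm$ of $\{0,Km\}$ during $[0,m]$. This region has area at most $4Vm^2$. A path counted in $Y^\times$ either stays in the region or has oscillation at least $Vm$. So for large $m$, the shifted mean of $Y^\times$ is at most
$$Km\,e^{m/24}\big(e^{-am}+2e^{-V^2m/8}\big)\le\tfrac12e^{-Bm}.$$
By (CM), $\mathbb P(Y^\times\le e^{-Bm})\ge\frac14e^{-C_Bm^2}$, where $C_B=4Va^2$ does not depend on $K$. By (FKG), for $|y|\le B$,
$$\mathbb P(Y^c\le2e^{-ym})\ge\tfrac14e^{-C_Bm^2}\,\mathbb P(Y^\circ\le e^{-ym}),$$
$$\mathbb P(Y\le2e^{-ym})\ge\tfrac14e^{-C_Bm^2}\,\mathbb P(Y^\circ\le e^{-ym})\ge\tfrac14e^{-C_Bm^2}\,\mathbb P(Y^c\le e^{-ym}).$$
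Both assertions now follow from $F_m\to L$ and the continuity of $L$. ∎

A *cell of slope $v$* is a parallelogram of height $m$ whose base $U$ has length $Km$ and whose top is $U-vm$. If its base is at time $s$, put
$$Y_{\rm cell}=\int_U\int_{U-vm}e^{v(x-y)-v^2m/2}\,\hat Z(s,x;s+m,y)\,dy\,dx .$$
Let $Y_{\rm cell}^\circ$ be the contribution of the paths staying inside the cell. By shear invariance, $(Y_{\rm cell},Y^\circ_{\rm cell})\overset d=(Y,Y^\circ)$. Cells with disjoint interiors have independent $Y^\circ_{\rm cell}$.

## 5. Proof of Theorem 1

We write $z+\eta$ for the vector $(z_i+\eta)$.

### 5.1 Localization

Convexity of $I$ follows from convexity of $\mathcal A$.

Choose $\alpha'\in(\alpha,1/t_*)$ and set
$$h^+=A+\frac{\alpha x^2}{2(1-\alpha t)},\qquad h^-=-A'+\frac{\alpha'x^2}{2(1-\alpha't)}.$$
Both satisfy $w_h=0$. Assumptions (A1) and (A2) give $h^+(0,\cdot)\ge f$. Choose $A'$ so that $h^-(q_i)\le z_i-3$ for all $i$. Then choose $R>2\max|x_i|$ so that $h^->h^+$ for $|x|\ge R$.

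Call $[0,t_*]\times[-R,R]$ the *window*. Suppose $h$ is Lipschitz on the window and satisfies there the constraints defining $I(z')$, where $z'\ge z-3$. Then $\max(\min(h,h^+),h^-)$, extended by $h^-$, is admissible on the whole strip. Its gradient agrees almost everywhere with that of $h$, $h^+$ or $h^-$, so its action is at most the action of $h$ on the window.

Thus for $z'\ge z-3$ we may compute $I(z')$ on the window. Taking $h=h^+-Ct$ with $C$ large shows that $I$ is finite. Being convex, it is continuous.

Enlarge $R$ so that, with probability tending to one,
$$\text{for each }i,\text{ the paths leaving }[-RT,RT]\text{ contribute at most }\tfrac12e^{Tz_i}\text{ to }e^{Th_T(q_i)}.\tag{14}$$
To see that this is possible, note that (A2) gives $\int e^{-\alpha'x^2/2T}\mu_T(dx)\le Ce^{AT}$. For large $T$, the mean of the contribution in (14) is therefore at most
$$e^{CT}\sup_{x\in\mathbb R}\Big\{\exp\Big(T\Big[\frac{\alpha'x^2}2-\frac{(x-x_i)^2}{2t_i}\Big]\Big)\,\mathbb P\big(\text{the bridge from }(0,Tx)\text{ to }Tq_i\text{ leaves }[-RT,RT]\big)\Big\},$$
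with $C$ independent of $R$. The expression in square brackets is bounded above and tends to $-\infty$ as $|x|\to\infty$. For $|x|\le R/2$, the exit probability is at most $2e^{-R^2T/(2t_*)}$. Markov's inequality gives (14) for large $R$.

### 5.2 The lower bound

Fix $\eta\in(0,1)$. By mollifying a near minimizer for $I(z-3\eta)$ and adding $\eta$, we obtain $g\in C_c^\infty(\mathbb R^2)$ with
$$g(0,\cdot)\ge f\text{ on }[-R,R],\qquad g(q_i)\le z_i-\eta,\qquad\iint_{\rm window}L(w_g)\le I(z-3\eta)+\eta .$$
Let $B$ bound $|w_g|$ and the first and second derivatives of $g$. Put $g_T(t,x)=Tg(t/T,x/T)$ and
$$\Lambda(s,x;t,y)=e^{g_T(s,x)}\,\hat Z(s,x;t,y)\,e^{-g_T(t,y)}.$$

Choose $\gamma\in(0,1)$ with $3\gamma t_*\le\eta/2$. Then take $K$ large, and finally $\delta$ small. Let $\mathcal G$ be the event that (14) holds and that (2) holds with $\gamma\delta$ in place of $\eta$. Then $\mathbb P(\mathcal G)\to1$. On $\mathcal G$, for $t-s\ge1$ and $|x|,|y|\le RT$,
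$$\Lambda\le\exp\Big(\gamma\delta T+B|x-y|+B(t-s)-\frac{(x-y)^2}{2(t-s)}\Big)\le e^{\gamma\delta T+(B+B^2/2)(t-s)}.\tag{15}$$

Divide time into *buffers* $[j\delta T,j\delta T+1]$ and *layers* $[j\delta T+1,(j+1)\delta T]$, for $(j+1)\delta\le t_*$. Each layer has height $m=\delta T-1$. Put $V=2B+2$ and $K'=K-2V-2B-1$.

In layer $j$, place overlapping cells with bases $[Tx_c,Tx_c+Km]$, where $x_c$ ranges over $K'\delta\mathbb Z\cap[-R-K\delta,R]$. Give cell $c$ the slope $v_c=\partial_xg(j\delta,x_c)$, and put $w_c=w_g(j\delta,x_c)$. For large $T$, every pair $(x,y)$ with $|x|\le RT$ and $|x-y|\le Vm$ belongs to the product of the base and the top of some cell.

Let
$$\mathcal E=\mathcal G\cap\bigcap_c\{Y_c\le e^{-w_cm}\},$$
where $Y_c$ is $Y_{\rm cell}$ for cell $c$. We claim that, for large $T$, $\mathcal E$ implies $h_T(q_i)\le z_i$ for all $i$.

If $\delta$ is small in terms of $K,B,\gamma$, Taylor's formula shows that between the base and top of cell $c$,
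$$\Lambda\le e^{\gamma\delta T+w_cm}\,e^{v_c(x-y)-v_c^2m/2}\,\hat Z .$$
For $|x-y|\ge Vm$, the first bound in (15) gives $\Lambda\le e^{\gamma\delta T}$. Hence on $\mathcal E$, across each layer,
$$\iint_{[-RT,RT]^2}\Lambda\,dx\,dy\le e^{2\gamma\delta T}.\tag{16}$$
Also, covering $[-R,R]$ by small intervals and using (A1),
$$\int_{[-RT,RT]}e^{-g_T(0,x)}\mu_T(dx)\le e^{o(T)}.$$

Expand $e^{Th_T(q_i)-Tg(q_i)}$ by Chapman–Kolmogorov into buffers, layers, and a last step of duration between $1$ and $\delta T$. Consider the part in which all points lie in $[-RT,RT]$. Bound the buffers and the last step by (15), and the layers by (16). This part is at most
$$\exp\big(T\,[\,3\gamma t_*+(1+B+B^2/2)\delta+o(1)\,]\big)\le\tfrac12e^{\eta T}$$
for small $\delta$. Together with (14) and $g(q_i)\le z_i-\eta$, this proves the claim.

By (FKG) and Proposition 6,
$$\liminf_{T\to\infty}T^{-2}\log\mathbb P(\mathcal E)\ge-\delta^2\sum_c\big(KL(w_c)+C_B\big).$$
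As $\delta\to0$, the right side tends to $-\frac1{K'}\iint_{\rm window}(KL(w_g)+C_B)$. Let $K\to\infty$ and then $\eta\to0$. Continuity of $I$ gives the lower bound in Theorem 1.

### 5.3 The upper bound

For $q=(s,x)$ and $q'=(t,y)$ with $0<s<t$, define
$$\bar h(q)=\int_0^1h_T(s,x+a/T)\,da,\qquad e(q,q')=\frac1T\int_0^1\!\!\int_0^1\log\hat Z(Ts,Tx+a;Tt,Ty+a')\,da\,da' .$$
These variables belong to $\mathcal C$, and the law of $e$ is translation invariant. Chapman–Kolmogorov and Jensen's inequality give
$$e(q,q')\le\bar h(q')-\bar h(q).\tag{17}$$

Fix $\eta\in(0,1)$ and a large constant $C$. Call an event *negligible* if its probability is $O(e^{-CT^2})$. We choose the parameters $\theta,M,\gamma,K,\delta,\varepsilon$ in that order, all before letting $T\to\infty$.

**Step 1: a priori bounds.** Let $t_{\min}=\min t_i$. For small $\theta<\min(1,t_{\min}/5)$, put
$$\Omega=[\theta,t_*]\times[-R-2,R+2],\qquad\Omega'=[2\theta,t_*-\theta]\times[-R-1,R+1].$$
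If $\theta$ is small enough and then $M$ is large enough, the following hold for each fixed $q=(s,x)\in\Omega$, outside a negligible event.

1. $\bar h(q)\ge-M$.
2. If $s\le3\theta$, then $\bar h(q)\ge\sup_{|x'-x|<2\theta}f(x')-\eta$.
3. If $\theta\le t_i-s\le3\theta$ and $|x-x_i|\le\theta$, then $\bar h(q)\le h_T(q_i)+\eta$.

Indeed, restrict the initial measure to $TU$, for an open interval $U$, and apply Jensen's inequality. This gives $T\bar h(q)\ge\log\mu_T(TU)+X_\pi$, in the notation of Lemma 4.

For item 1, take a fixed bounded $U$ with $\sup_Uf>-\infty$, and use (A1) and Lemma 4(b). For item 2, take $U=(x-2\theta,x+2\theta)$, and use (A1) and Lemma 4(a). For item 3, Jensen's inequality gives $Th_T(q_i)\ge T\bar h(q)+X_\pi$ for the time interval $[Ts,Tt_i]$, and Lemma 4(a) applies again.

By (A2) and a first moment bound, we may also choose $M$ so that $\mathbb P(\bar h(q)>M)\to0$ for every $q\in\Omega$.

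**Step 2: discretization.** Let $\Omega_\varepsilon=\Omega\cap\varepsilon\mathbb Z^2$, with $\varepsilon<\eta$. By (FKG), for large $T$ we lose at most a factor $2$ by intersecting the event in Theorem 1 with $\{\bar h\le M\text{ on }\Omega_\varepsilon\}$.

Round $\bar h$ up to $\varepsilon\mathbb Z$ on $\Omega_\varepsilon$. By (17) and Step 1,
$$\mathbb P\big(h_T(q_i)\le z_i\text{ for all }i\big)\le O(e^{-CT^2})+2\sum_a\mathbb P\big(e(q,q')\le a(q')-a(q)+\varepsilon\text{ on }\Omega_\varepsilon\big).\tag{18}$$
Here the constraints range over all time-ordered pairs of grid points. The sum is over the functions $a:\Omega_\varepsilon\to\varepsilon\mathbb Z\cap[-M-1,M+1]$ that satisfy the lower bounds in item 2 and satisfy $a\le z_i+2\eta$ at the points in item 3. The number of terms does not depend on $T$.

**Step 3: mollifying the thresholds.** Fix one such $a$. Let $\chi\ge0$ be smooth, supported in $[-\theta,\theta]^2$, and positive at the origin. On $\Omega'$ define
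$$g(q)=\frac{\sum_{r\in\varepsilon\mathbb Z^2}\chi(q-r)\,a(r)}{\sum_{r\in\varepsilon\mathbb Z^2}\chi(q-r)}.$$
There is $B=B(\theta,M)$ that bounds $|w_g|+4$ and the first and second derivatives of $g$, uniformly in $a$ and in small $\varepsilon$.

At grid points, $g$ is a convex combination of grid translates of $a$, with weights independent of the point. By translation invariance and (LC), the term of (18) indexed by $a$ is at most $\mathbb P(\mathcal E_g)$, where
$$\mathcal E_g=\{e(q,q')\le g(q')-g(q)+\varepsilon\text{ on }\Omega'\cap\varepsilon\mathbb Z^2\}.$$
The constraints on $a$ give
$$g(2\theta,x)\ge f(x)-\eta\quad(|x|\le R),\qquad g(t_i-2\theta,x_i)\le z_i+2\eta .$$
We claim that
$$\int_{2\theta}^{t_*-2\theta}\!\!\int_{-R}^RL(w_g)\,dx\,dt\ge I(z+5\eta).\tag{19}$$

Put $\sigma=1-4\theta/t_{\min}$. Define $\phi(t)=2\theta+\sigma t$ for $t\le t_{\min}$ and $\phi(t)=t-2\theta$ afterwards, and let
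$$h(t,x)=\sigma g(\phi(t),x)+2\eta.$$
We may assume that $\theta$ was chosen so small that $(1-\sigma)\sup_{[-R,R]}f_+\le\eta$ and $(1-\sigma)\max|z_i|\le\eta$. Then $h$ is admissible on the window for $I(z+5\eta)$.

Since $\sigma\le\phi'\le1$, we have $w_h(t,x)\le\sigma\phi'(t)\,w_g(\phi(t),x)$. The function $L$ is convex and nondecreasing with $L(0)=0$, so $L(w_h(t,x))\le\phi'(t)L(w_g(\phi(t),x))$. Integrating proves (19).

**Step 4: independent cells.** Tile $[2\theta+\delta,t_*-2\theta]\times[-R,R]$, up to boundary strips, by rectangles of height $\delta$ and width $(K+2B)\delta$. For each rectangle $c$, let $v_c$ and $w_c$ be the values of $\partial_xg$ and $w_g$ at its lower left corner. The dilation of this rectangle by $T$ contains a cell of slope $v_c$ and height $m=\delta T$.

We show that on $\mathcal E_g$, outside a negligible event,
$$Y_c^\circ\le Y_c\le e^{-(w_c-4\gamma)m}\quad\text{for every }c.\tag{20}$$

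Suppose the cell occupies the times $[Ts,T(s+\delta)]$. Cut its base and top into a fixed number of intervals of length at most $\varepsilon T$, and consider one pair $U,U'$. Choose a grid point $q$ with time in $[s-2\varepsilon,s-\varepsilon]$ and position within $\varepsilon$ of $U/T$. Similarly choose $q'$ with time in $[s+\delta+\varepsilon,s+\delta+2\varepsilon]$ and position within $\varepsilon$ of $U'/T$. For small $\varepsilon$, both lie in $\Omega'$.

Restrict the Chapman–Kolmogorov integral for $e(q,q')$ to $U\times U'$. Apply Jensen's inequality with the probability density proportional to $\hat Z(Ts,x;Ts+m,y)$ on $U\times U'$. This gives
$$Te(q,q')\ge\log\int_U\!\int_{U'}\hat Z(Ts,x;Ts+m,y)\,dy\,dx+X_{\pi}+X_{\pi'} .$$
The last two terms are of the form in Lemma 4, for the short time intervals before and after the cell. The measures $\pi,\pi'$ depend only on the noise during $[Ts,Ts+m]$, so they are independent of the noise in those intervals. For small $\varepsilon$, Lemma 4(a) shows that both terms are at least $-\gamma m$ outside a negligible event.

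Take $\delta$ small in terms of $K,B,\gamma$, and then $\varepsilon$ small. For every $(x,y)\in U\times U'$, Taylor's formula gives
$$T\big(g(q')-g(q)+\varepsilon\big)\le v_c(y-x)+\big(\tfrac12v_c^2-w_c\big)m+\gamma m .$$
So on $\mathcal E_g$, outside a negligible event, the pair $U,U'$ contributes at most $e^{-(w_c-3\gamma)m}$ to $Y_c$. Summing over the finitely many pairs proves (20).

The variables $Y_c^\circ$ are independent. By Proposition 6,
$$\limsup_{T\to\infty}T^{-2}\log\mathbb P(\mathcal E_g)\le-\min\Big\{C,\ \delta^2\sum_c\big(KL(w_c-4\gamma)-C_B\big)\Big\}.$$
Each rectangle has area $(K+2B)\delta^2$. Take $\gamma$ small, then $K$ large, then $\delta$ small. The second entry of the minimum is then at least the integral in (19) minus $\eta$. These choices depend on $g$ only through $B$, so they precede the choices of $\varepsilon$ and $a$.

From (18) and (19) we conclude that
$$\limsup_{T\to\infty}T^{-2}\log\mathbb P\big(h_T(q_i)\le z_i\text{ for all }i\big)\le-\min\{C,\ I(z+5\eta)-\eta\}.$$
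Let $C\to\infty$ and $\eta\to0$. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

**(a)** The measures $\mu_T=e^{H_0(x)}dx$ have profile $f=0$. By Theorem 1, the required rate is
$$J_1=\inf\{\mathcal A(h):\ h(0,\cdot)\ge0,\ h(1,0)\le-s\}\qquad(t_*=1).$$
Theorem 1 for $\mu_T=\delta_0$, together with (1), gives
$$J_2:=\inf\{\mathcal A(h):\ h(0,0)\ge0,\ h(2,0)\le-2s\}=\Phi(2s)\qquad(t_*=2).$$
We show that $J_2=2J_1$.

Let $h$ be admissible for $J_2$. Then $h^*(t,x)=-2s-h(2-t,x)$ is admissible and has the same action. By convexity, $g=(h+h^*)/2$ has no larger action. It satisfies $g(1,\cdot)=-s$, and its action is equally divided between $[0,1]$ and $[1,2]$. Thus $g(1+t,x)+s$ is admissible for $J_1$, with action at most $\mathcal A(h)/2$. Hence $2J_1\le J_2$.

Conversely, let $h$ be admissible for $J_1$. Replacing $h$ by $\min(h,0)$ does not increase the action, so we may assume $h(0,\cdot)=0$. Define
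$$g(t,x)=\begin{cases}-s-h(1-t,x),&0\le t\le1,\\-s+h(t-1,x),&1\le t\le2.\end{cases}$$
This function is admissible for $J_2$ and has action $2\mathcal A(h)$. Hence $J_2\le2J_1$.

**(b)** By Theorem 1 and (1), any measures with the profile of $\delta_0$ give the rate $\frac14\Phi(2s)$. We compare the Brownian data with two such families, using monotonicity in the initial data.

Outside an event of probability $e^{-cT^3}$, we have $H_0\ge-1$ on $[0,T^{-3}]$. The measures $e^{-1}\mathbf 1_{[0,T^{-3}]}\,dx$ have the profile of $\delta_0$. This gives the upper bound.

For the lower bound, choose $C$ so that $H_0(x)\le C(1+|x|)$ for all $x$ with probability at least $\frac12$. The function $T^{1/4}\min(|x|,T)$ has squared Cameron–Martin norm $O(T^{3/2})$. By (CM), with probability at least $e^{-O(T^{3/2})}$,
$$H_0(x)\le C(1+|x|)-T^{1/4}\min(|x|,T)\quad\text{for all }x .$$
The exponential of the right side again defines measures with the profile of $\delta_0$. Since $H_0$ is independent of $\xi$ and $T^{3/2}=o(T^2)$, the lower bound follows. ∎
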